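\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\G}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\large\bf Central limit theorem for the conductance of the Wegner orbital model:\\ universal conductance fluctuations in dimensions one, two and three}
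\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}\footnotesize
{\bf Abstract.} We consider the Wegner orbital model with $n$ orbitals per site on a box of length $L$ in $\mathbb Z^d$, $d\le3$, placed between two ideal leads. The Hamiltonian is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) block band matrix with independent, not necessarily Gaussian, entries. Let $L\to\infty$ with $L\le n^\delta$, for a small constant $\delta$. We prove that the centered conductance converges, without normalization, to a Gaussian variable with variance $\frac{12}{\beta}\sum\lambda^{-2}$, where $\lambda$ runs over the Laplace eigenvalues of the rescaled sample. This is the formula predicted in 1985 by Altshuler and by Lee and Stone. We also obtain the joint fluctuations of all moments of the transmission eigenvalues, Ohm's law, Dorokhov's bimodal law and, for $d\le2$, the weak localization correction. The proof derives a differential equation for the characteristic function by cumulant expansions and identifies its coefficient with a regularized determinant.

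\medskip
{\bf R\'esum\'e.} Nous d\'emontrons un th\'eor\`eme central limite pour la conductance du mod\`ele de Wegner \`a $n$ orbitales en dimension $d\le3$, lorsque la longueur de l'\'echantillon tend vers l'infini moins vite qu'une petite puissance de $n$. La variance limite est celle pr\'edite par Altshuler, Lee et Stone. Nous obtenons aussi la loi d'Ohm, la loi bimodale de Dorokhov et la correction de localisation faible.
\end{quote}

\section{Introduction}

\subsection{Conductance fluctuations of disordered metals}

A phase coherent conductor between two leads is described by its transmission matrix $t$. The eigenvalues $T_i\in[0,1]$ of $t^*t$ are called transmission eigenvalues. By Landauer's formula, the conductance in units of $e^2/h$ is the linear statistic
\[
g=\Tr t^*t=\sum_iT_i .
\]
For a diffusive sample of length $L$ and cross-section $A$, Ohm's law states that $g$ is proportional to $A/L$, and Dorokhov \cite{Dor} predicted that the $T_i$ have the bimodal density $g/(2T\sqrt{1-T})$. These statements play the role of a Law of Large Numbers.

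Using diagrammatic perturbation theory, Altshuler \cite{Alt} and Lee and Stone \cite{LS} found that in dimension $d\le3$ the fluctuations of $g$ are of order one, however large $g$ is. Their result (see also \cite{LSF}) is
\begin{equation}\label{ucf}
\Var g\longrightarrow\frac{12}{\beta}\sum_\lambda\lambda^{-2}.
\end{equation}
Here $\beta$ is the symmetry index, and $\lambda$ runs over the eigenvalues of minus the Laplacian of the sample rescaled to unit length, with Dirichlet conditions at the leads and Neumann conditions elsewhere. The limit depends neither on the size of the sample nor on the disorder, hence the name \emph{universal conductance fluctuations}. For a wire it equals $2/(15\beta)$. The fluctuations were predicted to be Gaussian in \cite{AKL}. For $\beta=1$ the mean of $g$ should in addition have a negative correction, called weak localization \cite{GLK}.

For wires there is a second approach, the Dorokhov--Mello--Pereyra--Kumar (DMPK) equation, which postulates an isotropic diffusion for the transfer matrix. Mello and Stone \cite{MS} derived the value $2/(15\beta)$ from it; we refer to the review \cite{Bee}, and to Wang and Wolfs \cite{WW} for recent results on the conductance fluctuations of the DMPK ensemble. Bachmann and De Roeck \cite{BD} and Bachmann, Butz and De Roeck \cite{BBD} obtained diffusions of this type from the Anderson model on a strip in a weak coupling limit, and Ohm's law for the DMPK equation was proved in \cite{BBD}. These methods are one-dimensional. We are not aware of a proof of \eqref{ucf} for a random Hamiltonian in dimension two or three, nor in dimension one away from weak coupling.

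\subsection{The Wegner orbital model}

In this paper we prove \eqref{ucf} for the $n$-orbital model of Wegner \cite{Weg}. Each site of a box in $\mathbb Z^d$ carries an $n\times n$ Wigner matrix, and neighboring sites are coupled by $n\times n$ matrices with independent entries. For a chain of Gaussian blocks, Iida, Weidenm\"uller and Zuk \cite{IWZ} computed the conductance fluctuations by a formal expansion of a supersymmetric integral.

We allow general entry distributions, any energy inside the band and any box shape. Theorem \ref{thm:ucf} gives the Central Limit Theorem (CLT) with variance \eqref{ucf}, jointly for all polynomial statistics of the $T_i$. Theorem \ref{thm:mean} gives Ohm's law, the bimodal law and the weak localization correction. We work in the regime $1\ll L\le n^\delta$, where $\delta>0$ is a small constant. We do not treat fixed $n$, nor wires whose length approaches the localization length.

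The proof is based on the method by which Li, Schnelli and Xu \cite{LSX}, building on Lytova and Pastur \cite{LP} and Landon and Sosoe \cite{LaS}, obtained the mesoscopic CLT for a Wigner matrix plus a deterministic diagonal matrix. There, a cumulant expansion and a local law give a closed differential equation for the characteristic function. The variance kernel is a derivative of $-\frac2\beta\log(1-I)$, with $I$ determined by the subordination equation, plus two terms that depend on the entry distribution and disappear on mesoscopic scales.

To bring this method to transport we use Nazarov's counting field \cite{Naz1}. It expresses a generating function of the $T_i$ as the determinant of two copies of the Hamiltonian plus a deterministic, non-Hermitian, block diagonal matrix. The number $I$ becomes a twisted random walk operator on the sample. Three new points have to be dealt with.

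First, the energy is real and only the boundary absorbs, so the Green function has no trivial bound. We factorize its free analogue on the Fock space, in the manner of Lehner \cite{Leh}, and transfer the bound with the concentration inequalities of \cite{BBvH,BvH}.

Second, the Helffer--Sj\"ostrand formula is not available. We integrate instead along a path on which the solution of the self-consistent equation is constant, a static form of the method of characteristics \cite{vSW}.

Third, the logarithm of the determinant of the twisted walk has no continuum limit for $d\ge2$. We show that the divergent and the model dependent parts do not contribute to the variance when $d\le3$. Determinants of this kind were derived heuristically in \cite{Naz2,CN}.

\subsection{Related models}

For a quantum dot, which corresponds to a single block, the limiting density of the transmission eigenvalues was obtained by Erd\H{o}s, Kr\"uger and Nemish \cite{EKN}. CLTs for the eigenvalues of Hermitian matrices with a fixed block structure, or with correlated entries, can be found in \cite{DMB,KN,EL}. For closed samples, Erd\H{o}s and Knowles \cite{EK} proved the Altshuler--Shklovskii formulas for band matrices, which are the spectral counterpart of \eqref{ucf}. Delocalization and quantum diffusion for block band matrices without leads were proved in \cite{YY,DYYY}, for much larger $L$ than we consider.

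\subsection{Structure of this paper}

Section \ref{sec:model} introduces the model and states the results. The equation for the characteristic function is proved in Sections \ref{sec:reduction}--\ref{sec:main}. The variance is computed in Section \ref{sec:variance} and the mean in Section \ref{sec:mean}. Two auxiliary lemmas are proved in the Appendix.

\subsection{Notation}

All limits are taken as $n\to\infty$. The positive constants $c,C$ do not depend on $n$. An event holds \emph{with overwhelming probability} if, for every $D$, its probability is at least $1-n^{-D}$ for large $n$. We set
\[
R:=n^\delta,
\]
and write $X=O_*(Y)$ if $|X|\le R^{\kappa}Y$ with overwhelming probability, where $\kappa$ is a numerical constant independent of $\delta$. The probability bounds are uniform in all indices and parameters. Only finitely many values of $\kappa\geq1$ occur, and we fix $\delta>0$ so small that $R^\kappa\le n^{1/100}$ for all of them.

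The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{\HS}$. We write $\tr$ for the trace of a $2\times2$ matrix and $\Tr$ for all other traces. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and $J:=-\ii\sigma_2$.

\section{Model and main results}\label{sec:model}

\subsection{Model and assumptions}

The sample is the box
\[
\Lambda:=\{1,\dots,L\}\times\{1,\dots,L_2\}\times\dots\times\{1,\dots,L_d\}.
\]
We set $A:=L_2\cdots L_d$ and $\eps:=1/(L+1)$.

\begin{assumption}\label{ass:box}
We have $d\in\{1,2,3\}$, $L\to\infty$, $L\le n^\delta$, and $L_i/L\to\ell_i\in[0,\infty)$ for $2\le i\le d$.
\end{assumption}

Let $\Delta$ be the lattice Laplacian with Dirichlet conditions in the first direction and Neumann conditions in the others,
\[
(\Delta f)(x):=\sum_{y\in\Lambda,\,|y-x|=1}\big(f(y)-f(x)\big)-(\mathbf 1_{x_1=1}+\mathbf 1_{x_1=L})f(x).
\]
Fix $0<\alpha<\frac1{2d}$ and define the variance profile $S:=1+\alpha\Delta$, a symmetric matrix with nonnegative entries. The orbitals are indexed by $\mathcal I:=\Lambda\times\{1,\dots,n\}$, ordered arbitrarily, and $[a]\in\Lambda$ is the site of $a\in\mathcal I$.

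\begin{assumption}\label{ass:H}
The matrix $H=H^*$ has entries $H_{ab}=(S_{[a][b]}/n)^{1/2}\xi_{ab}$, where:
\begin{enumerate}
\item The variables $\xi_{ab}$, $a\le b$, are independent and centered. Those with $a<b$ have a common law, and so do those with $a=b$. The two laws are fixed and have moments of all orders.
\item If $\beta=1$, then $\xi_{ab}$, $a<b$, is real with variance one. If $\beta=2$, its real and imaginary parts are independent, each with variance $\frac12$.
\end{enumerate}
\end{assumption}

We set $m_2:=\E\xi_{aa}^2$ and $c_4:=\E|\xi_{ab}|^4-1-\frac2\beta$, $a\neq b$.

Let $P_{\mathrm l}$ and $P_{\mathrm r}$ be the projections onto the orbitals of the faces $x_1=1$ and $x_1=L$, and let $P:=P_{\mathrm l}+P_{\mathrm r}$. To each of these orbitals we attach, with coupling $\sqrt\alpha$, a half-infinite chain with unit hopping. Fix an energy $E\in(-2,2)$. The Green function of a chain at its end point is
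\[
m:=\frac{-E+\ii\sqrt{4-E^2}}2,\qquad\text{so that}\qquad -\frac1m=E+m,\quad|m|=1,\quad\rho:=\im m>0 .
\]
Eliminating the chains gives the Green function of the open sample. The scattering matrix $\mathsf S$, acting on the range of $P$, and the transmission matrix are then given by the formula of Fisher and Lee \cite{FL}, which we take as the definition:
\begin{equation}\label{scatt}
G:=(H-E-\alpha mP)^{-1},\qquad\mathsf S:=1+2\ii\alpha\rho\,PGP,\qquad t:=P_{\mathrm r}\mathsf SP_{\mathrm l}.
\end{equation}
A vector $v$ in the kernel of $H-E-\alpha mP$ satisfies $Pv=0$ and $Hv=Ev$. If such vectors exist, the inverse is taken on their orthogonal complement. Since $G-G^*=2\ii\alpha\rho\,G^*PG$, the matrix $\mathsf S$ is unitary. In particular $\|t\|\le1$.

\subsection{The generating function and its self-consistent equation}

Define polynomials $p_k$ by
\begin{equation}\label{pk}
-\log\big(1-T\sin^2(\varphi/2)\big)=\sum_{k\ge1}p_k(T)\,(\varphi/2)^{2k}.
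\end{equation}
Thus $p_1(T)=T$ and $p_2(T)=\frac12T^2-\frac13T$. Since $p_k$ has degree $k$, the $p_k$ form a basis of the polynomials vanishing at zero.

For $\varphi\in\C$ let $Q(\varphi):=\sigma_3\cos\varphi+\sigma_1\sin\varphi$ and $\Sigma(\varphi):=\re m+\ii\rho\,Q(\varphi)$. On $\C^{\mathcal I}\otimes\C^2$ we consider the deformed matrix
\[
K(\varphi):=(H-E)\otimes1-\alpha P_{\mathrm l}\otimes\Sigma(0)-\alpha P_{\mathrm r}\otimes\Sigma(\varphi).
\]
The following lattice version of the identity of \cite{Naz1} is proved in the Appendix.

\begin{lemma}\label{lem:det}
If $K(0)$ is invertible, then $\det K(\varphi)=\det K(0)\cdot\det\big(1-\sin^2(\varphi/2)\,t^*t\big)$.
\end{lemma}

From now on we write $H$ for $H\otimes1$. A matrix $Z$ on $\C^{\mathcal I}\otimes\C^2$ consists of $2\times2$ blocks $Z_{ab}$. A \emph{profile} is a family $X=(X_x)_{x\in\Lambda}$ of $2\times2$ matrices, identified with the block diagonal matrix $X_{ab}=\delta_{ab}X_{[a]}$. We use the profiles
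\[
(SX)_x:=\sum_yS_{xy}X_y,\qquad(\tau X)_x:=X_x^{\mathsf T},\qquad\av Z_x:=\frac1n\sum_{a:[a]=x}Z_{aa}.
\]
The self-consistent equation for $K(\varphi)^{-1}$ is the boundary value problem
\begin{equation}\label{dyson}
-M_x^{-1}=E+(1-2\alpha)M_x+\alpha(M_{x-1}+M_{x+1}),\quad1\le x\le L;\qquad M_0=\Sigma(0),\quad M_{L+1}=\Sigma(\varphi).
\end{equation}
In Lemma \ref{lem:profile} we construct a solution $M=M(\varphi)$, analytic in $\varphi$, with $M_x^{\mathsf T}=M_x$. We regard it as a profile depending only on the first coordinate. Then \eqref{dyson} says that
\begin{equation}\label{KM}
K(\varphi)=H+M^{-1}+SM .
\end{equation}
For two parameters $\varphi,\varphi'$ we write $M':=M(\varphi')$ and define the operator $\cC X:=MXM'$ on profiles. By Lemma \ref{lem:stab} there is a constant $\varphi_0\in(0,1)$ such that $\log(1-\cC S):=-\sum_{k\ge1}(\cC S)^k/k$ converges for $|\varphi|,|\varphi'|\le\varphi_0$.

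\subsection{Main results}

Fix real numbers $y_1,\dots,y_{k_0}$. Define
\[
Y:=\sum_ky_k\Tr p_k(t^*t),\qquad Y^\circ:=Y-\E Y,\qquad\dd\nu(\varphi):=-\sum_k\frac{4^ky_k}{2\pi\ii}\frac{\dd\varphi}{\varphi^{2k+1}}\quad\text{on }|\varphi|=\varphi_0 .
\]
Integration against $\nu$ extracts Taylor coefficients. By \eqref{pk},
\begin{equation}\label{Ynu}
Y=\int\Tr\log\big(1-\sin^2(\varphi/2)\,t^*t\big)\,\dd\nu(\varphi),\qquad\int\dd\nu=0 .
\end{equation}
We introduce the kernel
\begin{equation}\label{kernel}
\mathcal K(\varphi,\varphi'):=-\frac2\beta\Tr\log(1-\cC S)+\Big(m_2-\frac2\beta\Big)\sum_xS_{xx}\tr M_x\tr M'_x+\frac{c_4}2\sum_{x,y}S_{xy}^2\tr(M_xM_y)\tr(M'_xM'_y)
\end{equation}
and, with $\varphi'=\varphi$ in the definition of $\cC$, the functions
\begin{align}
\Xi(\varphi)&:=\frac12\sum_{x,y}S_{xy}\tr(M_xM_y)-\sum_x\log\det M_x,\label{Xi}\\
b(\varphi)&:=\Big(\frac1\beta-\frac12\Big)\Tr\big[\tau\log(1-\cC S)\big]-\frac12\Big(m_2-\frac2\beta\Big)\sum_xS_{xx}\tr M_x^2-\frac{c_4}4\sum_{x,y}S_{xy}^2\tr(M_xM_yM_xM_y).\label{bias}
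\end{align}
Here $\det M_x$ is close to one, and we use the principal logarithm.

\begin{proposition}\label{prop}
Suppose that Assumptions \ref{ass:box} and \ref{ass:H} hold, and set $V_n:=\iint\mathcal K\,\dd\nu\,\dd\nu$. Then the characteristic function $\psi(\lambda):=\E e^{\ii\lambda Y^\circ}$ satisfies
\begin{equation}\label{ode}
\psi'(\lambda)=-\lambda V_n\psi(\lambda)+O\big((1+\lambda^4)n^{-1/4}\big).
\end{equation}
More generally, fix $q\ge0$ and let $f\in C^4(\mathbb R)$ satisfy $|f^{(i)}(y)|\le(1+|y|)^q$ for $0\le i\le4$. Then
\begin{equation}\label{stein}
\E[Y^\circ f(Y^\circ)]=V_n\,\E f'(Y^\circ)+O(n^{-1/4}\mathcal N),\qquad\mathcal N:=\E(1+|Y^\circ|)^q.
\end{equation}
The expectation is given by
\begin{equation}\label{mean}
\E Y=\int(n\,\Xi+b)\,\dd\nu+O(n^{-1/4}).
\end{equation}
\end{proposition}

The quantities $V_n$ and $b$ depend on all parameters of the model. Their limits as $L\to\infty$ are expressed through the spectral zeta function of the rescaled sample,
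\[
\zeta(k):=\sum_{s_1\ge1}\ \sum_{s_2,\dots,s_d\ge0}\Big[\pi^2\Big(s_1^2+\sum_{i=2}^d\frac{s_i^2}{\ell_i^2}\Big)\Big]^{-k},\qquad k\ge2 .
\]
Directions with $\ell_i=0$ are omitted from this sum.

\begin{theorem}[Universal conductance fluctuations]\label{thm:ucf}
Under Assumptions \ref{ass:box} and \ref{ass:H}, the variables $\Tr p_k(t^*t)-\E\Tr p_k(t^*t)$, $k\ge1$, converge jointly, in distribution and with all moments, to centered Gaussian variables with covariances
\begin{equation}\label{cov}
V_{jk}=\frac4\beta\binom{2j+2k}{2j}\frac{\zeta(j+k)}{j+k}.
\end{equation}
In particular, $g-\E g$ is asymptotically Gaussian and $\Var g\to\frac{12}\beta\zeta(2)$.
\end{theorem}

\begin{theorem}[Ohm's law and weak localization]\label{thm:mean}
Let $g_0:=\alpha(4-E^2)\,nA/(L+1)$. Under Assumptions \ref{ass:box} and \ref{ass:H},
\begin{equation}\label{wl}
\E g=g_0-\Big(\frac2\beta-1\Big)\frac{2\Tr(-\Delta)^{-1}}{(L+1)^2}+O\Big(\frac AL\Big).
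\end{equation}
For $\beta=1$ this gives $\E g=g_0-\frac13+O(L^{-1})$ if $d=1$, and $\E g=g_0-\frac{L_2}{\pi L}\log L+O(1)$ if $d=2$ and $\ell_2>0$. Moreover, for both values of $\beta$ and all $d\le 3$, the measure $g_0^{-1}\sum_iT_i\delta_{T_i}$ converges weakly in probability to $\dd T/(2\sqrt{1-T})$ on $[0,1]$.
\end{theorem}

{\it Remark:} The covariances \eqref{cov} do not depend on $E$, $\alpha$ or the laws of the entries. For a wire, that is, if $d=1$ or all $\ell_i=0$, we have $\zeta(2)=\frac1{90}$, $\zeta(3)=\frac1{945}$ and $\zeta(4)=\frac1{9450}$. Hence $\Var g\to\frac2{15\beta}$. The shot noise power $\sum_iT_i(1-T_i)$ corresponds to $\frac13p_1-2p_2$ and has limiting variance $\frac{46}{2835\beta}$, as predicted in \cite{dJB}. For a square, $\Var g\to2\mathsf G/(\beta\pi^2)\approx0.186/\beta$, where $\mathsf G$ is Catalan's constant.

\section{Proof of Proposition \ref{prop}}\label{sec:reduction}

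In this section we deduce Proposition \ref{prop} from Lemmas \ref{lem:norm} and \ref{lem:main}. For $0\le u\le1$ and $|\varphi|\le\varphi_0$ define
\[
K_u(\varphi):=uH+M^{-1}+u^2SM,\qquad\G_u(\varphi):=K_u(\varphi)^{-1}.
\]
Then $\G_0=M$, and $K_1=K$ by \eqref{KM}. Let $\mathsf N(H)$ be the supremum of $\|\G_u(\varphi)\|$ over these parameters, with the value $\infty$ if some $K_u(\varphi)$ is singular. The next lemma is proved in Section \ref{sec:green}.

\begin{lemma}\label{lem:norm}
With overwhelming probability, $\mathsf N(H)\le R^5$.
\end{lemma}

\emph{We adopt the convention that every expression containing a Green function $\G_u(\varphi)$ is set to zero if $\mathsf N(H)>3R^5$.} Since $\|t\|\le1$, such expressions and $f(Y^\circ)$ are then bounded by a power of $n$. Therefore bounds of the form $O_*(\cdot)$ may be used inside expectations.

Suppose that $\mathsf N(H)\le3R^5$, and set
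\begin{equation}\label{F}
F(\varphi):=\int_0^1\Tr\big[\G_u(\varphi)(H+2uSM)\big]\dd u .
\end{equation}
The integrand is $\partial_u\log\det K_u$, so $e^{F(\varphi)}=\det K(\varphi)\prod_x(\det M_x)^n$. We have $\det M_x(0)=1$. By Lemma \ref{lem:det} and continuity in $\varphi$,
\[
F(\varphi)-F(0)=\Tr\log\big(1-\sin^2(\varphi/2)t^*t\big)+n\sum_x\log\det M_x .
\]
Together with \eqref{Ynu} this gives
\begin{equation}\label{YF}
Y=\int\Big(F(\varphi)-n\sum_x\log\det M_x(\varphi)\Big)\dd\nu(\varphi).
\end{equation}

Write $H=\sum_eh_eB_e$, where the $h_e$ are the independent real coordinates of $H$. In terms of matrix units, $B_e$ is one of $E_{aa}$, $E_{ab}+E_{ba}$ or, if $\beta=2$, $\ii(E_{ab}-E_{ba})$, with $a<b$. There are $O(n^2|\Lambda|)$ coordinates, and $O(n)$ of them involve a given index $a$. With $\partial_e:=\partial/\partial h_e$ we have
\begin{equation}\label{deriv}
\partial_e\G_u=-u\,\G_uB_e\G_u,\qquad\partial_eY=\int\Tr\big(B_e\G_1(\varphi')\big)\dd\nu(\varphi').
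\end{equation}

With overwhelming probability, all $h_e$ lie in $I_n:=[-Rn^{-1/2},Rn^{-1/2}]$. Let $\Omega_e$ be the event that $\mathsf N\le2R^5$ holds for the matrix in which $h_e$ is replaced by zero. This event is independent of $h_e$. By Lemma \ref{lem:norm} and a Neumann series it has overwhelming probability, and on it $\mathsf N\le3R^5$ for every value of $h_e$ in $I_n$. We use the cumulant expansion (see e.g. \cite{LP,LSX}) in the following form, proved in the Appendix.

\begin{lemma}[Cumulant expansion]\label{lem:cumulant}
Let $l\ge1$. Let $\Phi$ be a function of $H$ which, on $\Omega_e$, is $C^{l+1}$ in $h_e\in I_n$. Suppose that $\Phi,\partial_e\Phi,\dots,\partial_e^l\Phi$, extended by the above convention, are bounded by a power of $n$. Let $\varkappa_k(h_e)$ denote the cumulants of $h_e$. Then, for every $D$,
\[
\E[h_e\Phi]=\sum_{k=1}^l\frac{\varkappa_{k+1}(h_e)}{k!}\E[\partial_e^k\Phi]+O\Big(n^{-\frac{l+2}2}\,\E\Big[\mathbf 1_{\Omega_e}\sup_{h_e\in I_n}|\partial_e^{l+1}\Phi|\Big]+n^{-D}\Big).
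\]
\end{lemma}

The main technical result is the following lemma, proved in Section \ref{sec:main}.

\begin{lemma}\label{lem:main}
Let $f$ be as in Proposition \ref{prop}. Uniformly in $|\varphi|\le\varphi_0$,
\[
\E\big[f(Y^\circ)F(\varphi)\big]=\Big(\frac n2\sum_{x,y}S_{xy}\tr(M_xM_y)+b(\varphi)\Big)\E f(Y^\circ)+\E f'(Y^\circ)\int\mathcal K(\varphi,\varphi')\dd\nu(\varphi')+O(n^{-1/4}\mathcal N).
\]
\end{lemma}

Integrating against $\nu$ and using \eqref{YF}, we obtain
\[
\E[Yf(Y^\circ)]=\E f(Y^\circ)\int(n\,\Xi+b)\dd\nu+V_n\E f'(Y^\circ)+O(n^{-1/4}\mathcal N).
\]
The choice $f=1$ gives \eqref{mean}. Subtracting $\E Y\,\E f(Y^\circ)$ then gives \eqref{stein}. Finally, \eqref{ode} follows from \eqref{stein} with $f(y)=e^{\ii\lambda y}/(1+\lambda^4)$ and $q=0$. This proves Proposition \ref{prop}.

\section{Properties of the profile and of the Green function}

\subsection{Properties of $M$}

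\begin{lemma}\label{lem:profile}
There is a constant $c_0>0$ such that, for $|\eps\varphi|\le c_0$, equation \eqref{dyson} has a solution of the form
\[
M_x=U_xD_xU_x^{-1},\qquad D_x=\diag(m_x^+,m_x^-),\qquad U_x=e^{\theta_xJ/2},\qquad0\le x\le L+1 .
\]
The functions $m_x^\pm(\varphi)$ are analytic and even. The functions $\theta_x(\varphi)$ are analytic and odd, with $\theta_0=0$ and $\theta_{L+1}=\varphi$. Uniformly in $x$ and $L$,
\begin{equation}\label{expansion}
\theta_{x+1}-\theta_x=\eps\varphi+O(|\eps\varphi|^3),\qquad m_x^\pm=m^{\pm1}\Big(1+\Big(\frac\alpha2+r_x^\pm\Big)(\eps\varphi)^2+O(|\eps\varphi|^4)\Big),
\end{equation}
where the $r_x^\pm$ do not depend on $\varphi$ and $|r_x^\pm|\le Ce^{-c\min(x,L+1-x)}$.
\end{lemma}

\begin{proof}
Write $m_x^\pm=a_x\pm\ii b_x$, so that $M_x=a_x+\ii b_xQ(\theta_x)$. In particular $M_x$ is symmetric. We prescribe $m_x^\pm=m^{\pm1}$ at $x=0$ and $x=L+1$. Using
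\[
Q(\theta_y)=\cos(\theta_y-\theta_x)Q(\theta_x)+\sin(\theta_y-\theta_x)Q(\theta_x+\tfrac\pi2),
\]
we decompose \eqref{dyson} along the matrices $1$, $Q(\theta_x)$ and $Q(\theta_x+\frac\pi2)$. The last component vanishes if, for some number $j$,
\begin{equation}\label{current}
b_xb_{x+1}\sin(\theta_{x+1}-\theta_x)=\rho^2j,\qquad0\le x\le L .
\end{equation}
The other two components then read
\begin{equation}\label{radial}
-\frac1{m_x^\pm}=E+(1-2\alpha)m_x^\pm+\alpha(m_{x-1}^\pm+m_{x+1}^\pm)\mp\ii\alpha\sum_{|y-x|=1}b_y\bigg(1-\sqrt{1-\frac{\rho^4j^2}{b_x^2b_y^2}}\bigg).
\end{equation}

We first solve \eqref{radial} for given $j$. At $j=0$ it has the solution $m_x^\pm=m^{\pm1}$. The linearization at this solution is $m^{\mp2}-S_1$, where $S_1$ is the $L\times L$ tridiagonal matrix with diagonal entries $1-2\alpha$ and off-diagonal entries $\alpha$. Since $|m|=1$ and $m^2\ne1$, we have $|m^{\mp2}-(1-2\alpha)|>2\alpha$. By a Neumann series, the entries of $(m^{\mp2}-S_1)^{-1}$ are bounded by $Ce^{-c|x-y|}$, uniformly in $L$.

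Both sides of \eqref{radial} are analytic and bounded on an $\ell^\infty$ ball of radius independent of $L$. The contraction principle therefore gives a bounded solution, analytic in $j^2$, for $|j|\le c$. Its derivative $\mu^\pm$ with respect to $j^2$ at zero solves
\[
(m^{\mp2}-S_1)\mu^\pm=\mp\ii\alpha\rho .
\]
The constant $\frac\alpha2m^{\pm1}$ satisfies this equation at all $x$ other than $1$ and $L$. Hence $\mu_x^\pm=m^{\pm1}(\frac\alpha2+r_x^\pm)$, with $r_x^\pm$ as claimed.

Now define the $\theta_x$ by $\theta_0=0$ and \eqref{current}. Then $\theta_{x+1}-\theta_x=j+O(|j|^3)$, and $\eps\theta_{L+1}=j+O(|j|^3)$ is an odd analytic function of $j$. It can be inverted on a disc of radius independent of $L$. This gives an odd function
\begin{equation}\label{j}
j(\varphi)=\eps\varphi+O(|\eps\varphi|^3)
\end{equation}
for which $\theta_{L+1}=\varphi$, and \eqref{expansion} follows.
\end{proof}

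For $|\varphi|\le1$ the angles $\theta_x$ are bounded. Hence $M$ and $M^{-1}$ are bounded and Lipschitz in $\varphi$, uniformly in $L$.

\begin{lemma}[Stability]\label{lem:stab}
There is a constant $\varphi_0\in(0,1)$ such that the following holds for $|\varphi|,|\varphi'|\le\varphi_0$. If $\mathcal A$ is one of the maps $X\mapsto M^*(SX)M$, $X\mapsto M(SX)M^*$ or $\cC S$, then
\[
\|\mathcal A^kX\|\le Ce^{-ck/L^2}\|X\|,\qquad k\ge0 .
\]
In particular, $\|(1-s\,\cC S)^{-1}X\|\le CL^2\|X\|$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
For $0\le x\le L+1$ let $w_x:=2-(\eps x)^2\in[1,2]$ and
\[
X_x:=w_x(U_x^{-1})^*U_x^{-1}=w_xe^{-\sigma_2\im\theta_x}.
\]
Then $c\le X_x\le C$. We add to $SX$ the positive terms with $y=0$ and $y=L+1$, and use \eqref{expansion} and $|w_{x+1}-w_{x-1}|\le4\eps$. This gives
\[
U_x^*(SX)_xU_x\le(1-2\alpha)w_x+\alpha\sum_{|y-x|=1}w_ye^{\sigma_2\im(\theta_x-\theta_y)}\le w_x-2\alpha\eps^2+C\varphi_0\eps^2 .
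\]
Also $\|D_x\|^2\le1+C\varphi_0^2\eps^2$. For small $\varphi_0$ we conclude that $M^*(SX)M\le(1-\frac\alpha2\eps^2)X$.

The first map preserves positivity, so $\|\mathcal A^k1\|\le Ce^{-ck/L^2}$ for this map. Since $M^*=\overline M$, complex conjugation gives the same bound for the second map. Next,
\[
\big((\cC S)^kX\big)_{x_0}=\sum_{x_1,\dots,x_k\in\Lambda}S_{x_0x_1}\cdots S_{x_{k-1}x_k}\,(M_{x_0}\cdots M_{x_{k-1}})\,X_{x_k}\,(M'_{x_{k-1}}\cdots M'_{x_0}).
\]
By the Cauchy--Schwarz inequality, the norm of this sum is at most $\|X\|$ times the geometric mean of $\|\mathcal A^k1\|$ for the second map at $\varphi$ and $\|\mathcal A^k1\|$ for the first map at $\varphi'$. The same argument applies to the first two maps with a general $X$.
\end{proof}

\subsection{The norm of the Green function}\label{sec:green}

We use the following result of Brailovskaya and van Handel, which combines their universality theorem with the Gaussian case treated in \cite{BBvH}.

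\begin{theorem}[\cite{BvH}, Section 2]\label{thm:bvh}
Let $Z=Z_0+\sum_eh_eZ_e$, where $Z_0$ and the $Z_e$ are deterministic self-adjoint $D\times D$ matrices, and the $h_e$ are independent centered real random variables with $\|h_eZ_e\|\le r$ almost surely. Let $\sigma^2:=\|\E(Z-Z_0)^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $Z$. Set
\[
Z_{\rm free}:=Z_0\otimes1+\sum_e(\Var h_e)^{1/2}Z_e\otimes s_e,
\]
where the $s_e$ are free standard semicircular elements. For $y\ge0$, with probability at least $1-2De^{-y}$, every eigenvalue of $Z$ is within distance
\[
C\big(v^{1/2}\sigma^{1/2}(\log D)^{3/4}+vy^{1/2}+r^{1/3}\sigma^{2/3}y^{2/3}+ry\big)
\]
of the spectrum of $Z_{\rm free}$, where $C$ is a universal constant.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
Realize $s_e=l_e+l_e^*$ on the full Fock space, where $l_e^*l_{e'}=\delta_{ee'}$. Set $\ell:=\sum_e(\Var h_e)^{1/2}B_e\otimes l_e$, so that $H_{\rm free}=\ell+\ell^*$. For a profile $X$ we have $\ell^*X\ell=\E[HXH]=\widetilde SX$, where
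\[
\widetilde S_{xy}:=S_{xy}\big(1+\delta_{xy}(m_2-1)/n\big).
\]
Hence
\begin{equation}\label{fock}
uH_{\rm free}+M^{-1}+u^2\widetilde SM=(1+u\ell^*M)\,M^{-1}(1+uM\ell).
\end{equation}
Moreover, $\|(\ell M)^k\|^2$ is the norm of the $k$-th iterate of $X\mapsto M^*(\widetilde SX)M$ applied to the identity, and similarly with $M^*$ in place of $M$. Since $0\le\widetilde S_{xy}\le(1+C/n)S_{xy}$ and $L^2\ll n$, Lemma \ref{lem:stab} gives
\[
\|(M\ell)^k\|+\|(\ell^*M)^k\|\le Ce^{-ck/L^2}.
\]
By Neumann series, the operator \eqref{fock} has an inverse of norm at most $CL^4$. The same holds after replacing $\widetilde S$ by $S$, which is a perturbation of size $O(1/n)$.

We apply Theorem \ref{thm:bvh} to $Z=\left(\begin{smallmatrix}0&K_u\\K_u^*&0\end{smallmatrix}\right)$. To do so we first truncate each $h_e$ to $I_n$ and restore its mean and variance by an affine map. With overwhelming probability this changes $H$ by at most $n^{-1}$ in norm. We then have $\sigma\le C$, $v\le Cn^{-1/2}$ and $r\le CRn^{-1/2}$. For $y=(\log n)^2$ the distance in the theorem is at most $n^{-1/7}$.

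The spectrum of $Z_{\rm free}$ avoids $(-cL^{-4},cL^{-4})$. Hence, with overwhelming probability, the smallest singular value of $K_u(\varphi)$ is at least $\frac c2L^{-4}$. This singular value is Lipschitz in $(u,\varphi)$, with constant $O(1+\|H\|)$. A union bound over a net of polynomial size concludes the proof, since $CL^4\le R^5$ for large $n$.
\end{proof}

\subsection{The local law}

\begin{lemma}\label{lem:local}
Let $\G=\G_u(\varphi)$ and $\G'=\G_{u'}(\varphi')$, and let $X$ be a deterministic profile with $\|X\|\le1$. Then
\begin{gather}
\G_{aa}=M_{[a]}+O_*(n^{-1/2}),\qquad\av\G=M+O_*(n^{-1}),\label{ll1}\\
\av{\G X\G'}=(1-uu'\cC S)^{-1}\cC X+O_*(n^{-1/2}).\label{ll2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: Concentration.} Let $\Phi^{(e)}$ be the value of a function $\Phi$ of $H$ after $h_e$ has been replaced by an independent copy. By \cite[Theorem 2]{BBLM},
\[
\E|\Phi-\E\Phi|^p\le C_p\,\E\Big(\sum_e|\Phi-\Phi^{(e)}|^2\Big)^{p/2},\qquad p\ge2 .
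\]
By Markov's inequality it suffices to bound the sum on the event where $\mathsf N(H)\le R^5$ and all coordinates and their copies lie in $I_n$.

Let $e$ involve the indices $b,c$. The resolvent expansion to second order gives
\[
\|\G_{aa}-\G_{aa}^{(e)}\|\le O_*(n^{-1/2})\big(\|\G_{ab}\|\|\G_{ca}\|+\|\G_{ac}\|\|\G_{ba}\|\big)+O_*(n^{-1})\big(\|\G_{ab}\|+\|\G_{ac}\|\big).
\]
We have $\sum_b(\|\G_{ab}\|^2+\|\G_{ba}\|^2)\le C\|\G\|^2$. So the sum of the squares over $e$ is $O_*(n^{-1})$, and $\G_{aa}-\E\G_{aa}=O_*(n^{-1/2})$.

Next let $\Phi$ be an entry of $\av\G_x$ or of $\av{\G X\G'}_x$. By \eqref{deriv}, $\partial_e\Phi=n^{-1}\Tr(B_eZ)$ for a matrix $Z$ of norm $O_*(1)$ that does not depend on $e$. Thus
\[
\sum_e|\partial_e\Phi|^2\le Cn^{-2}\|Z\|_{\HS}^2=O_*(n^{-1}).
\]
Also $\sup_{h_e\in I_n}|\partial_e^2\Phi|=O_*(n^{-1})$. By Taylor's formula, $\sum_e|\Phi-\Phi^{(e)}|^2=O_*(n^{-2})$. Hence $\Phi-\E\Phi=O_*(n^{-1})$.

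\emph{Step 2: One Green function.} For any matrix $Z$,
\[
\sum_e\Var(h_e)B_eZB_e=S\av Z+\mathcal T[Z],\qquad\text{with}\qquad\|\mathcal T[Z]_{ab}\|\le Cn^{-1}\|Z_{ba}\|.
\]
By the Cauchy--Schwarz inequality, $\|(\mathcal T[Z]Z')_{aa}\|\le Cn^{-1}\|Z\|\|Z'\|$ for any $Z'$.

We apply Lemma \ref{lem:cumulant} with $l=2$ to $\E(H\G)_{aa}=\sum_e\E[h_e(B_e\G)_{aa}]$, a sum of $O(n)$ terms. The remainders add up to $O_*(n^{-1})$. If $e$ involves $a$ and $b\ne a$, then each term of $(B_e\G B_e\G B_e\G)_{aa}$ contains $\G_{ab}$ or $\G_{ba}$. Since $\sum_b(\|\G_{ab}\|+\|\G_{ba}\|)=O_*(n^{1/2})$, the third cumulants also contribute $O_*(n^{-1})$. Therefore
\[
\E(H\G)_{aa}=-u\,\E\big[(S\av\G)_{[a]}\G_{aa}\big]+O_*(n^{-1}).
\]
Set $v:=\E\av\G-M$. The identity $(K_u\G)_{aa}=1$ and Step 1 give
\begin{equation}\label{approxdyson}
(M^{-1}-u^2Sv)_{[a]}\,\E\G_{aa}=1+O_*(n^{-1}).
\end{equation}
Averaging over the orbitals of each site, we find, with $\varphi'=\varphi$ in $\cC$,
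\[
(1-u^2\cC S)v=u^2M(Sv)v+O_*(n^{-1}).
\]
By Lemma \ref{lem:stab}, $\|v\|\le CL^2\|v\|^2+O_*(n^{-1})$. The deterministic profile $v$ is continuous in $u$, and it is $O(n^{-1})$ at $u=0$. It follows that $v=O_*(n^{-1})$ for all $u$. Now \eqref{approxdyson} and Step 1 give \eqref{ll1}.

\emph{Step 3: Two Green functions.} Let $Z:=\G X\G'$. Then $K_uZ=X\G'$ and $\partial_eZ=-u\G B_eZ-u'ZB_e\G'$. Lemma \ref{lem:cumulant} with $l=1$ yields
\[
\E\av{HZ}=-u\,\E\big[(S\av\G)\av Z\big]-u'\,\E\big[(S\av Z)\av{\G'}\big]+O_*(n^{-1/2}).
\]
We insert this in $\E\av{K_uZ}=X\E\av{\G'}$ and use \eqref{ll1}. The terms containing $u^2SM$ cancel, and we are left with
\[
M^{-1}\E\av Z-uu'(S\,\E\av Z)M'=XM'+O_*(n^{-1/2}).
\]
Multiplying by $M$ and using Lemma \ref{lem:stab} and Step 1, we obtain \eqref{ll2}.
\end{proof}

\section{Proof of Lemma \ref{lem:main}}\label{sec:main}

Fix $u$ and $\varphi$. We abbreviate $\G:=\G_u(\varphi)$, $\G':=\G_1(\varphi')$, $f:=f(Y^\circ)$ and $f':=f'(Y^\circ)$. We write $\approx$ for equality up to $O(n^{-1/4}\mathcal N)$. Note that a random error $O_*(n^{-1/2})$, multiplied by $f^{(i)}(Y^\circ)$, has expectation $\approx0$. Lemma \ref{lem:cumulant} with $l=3$ gives
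\begin{equation}\label{sum}
\E\big[f\Tr(\G H)\big]\approx I_1+I_2+I_3,\qquad I_k:=\sum_e\frac{\varkappa_{k+1}(h_e)}{k!}\E\,\partial_e^k\big[f\Tr(B_e\G)\big].
\end{equation}

To justify the error term, we describe these derivatives. By \eqref{deriv}, $\partial_e^k[f\Tr(B_e\G)]$ is a finite sum of integrals against copies of $\nu$. Each integrand is a derivative of $f$ times a product of traces $\Tr(B_e\G^{(1)}B_e\G^{(2)}\cdots)$ of Green functions, with $k+1$ factors $B_e$ in total. On $\Omega_e$ each such trace is $O_*(1)$, uniformly in $h_e\in I_n$. In particular, $Y$ varies by at most one as $h_e$ runs through $I_n$. Thus the remainders in \eqref{sum} add up to $O_*(n^2\cdot n^{-5/2})\mathcal N$.

For the same reason, the $O_*(n)$ diagonal coordinates contribute $\approx0$ to $I_2$ and $I_3$. If $e$ involves $a\ne b$, then $B_e$ exchanges $a$ and $b$. This gives the following parity rule:
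\begin{equation}\label{parity}
\parbox{0.85\textwidth}{When a trace with $k$ factors $B_e$ is expanded in blocks of the Green functions, the number of off-diagonal blocks in each term has the parity of $k$.}
\end{equation}
We also use that, for any of our Green functions,
\begin{equation}\label{hs}
\sum_{a,b}\|\G_{ab}\|^2\le\|\G\|_{\HS}^2=O_*(n).
\end{equation}

\subsection{Estimate on $I_1$}

By \eqref{deriv},
\[
I_1=\int\E[f'A_1]\,\dd\nu(\varphi')-u\,\E[fA_2],
\]
where
\[
A_1:=\sum_e\Var(h_e)\Tr(B_e\G)\Tr(B_e\G'),\qquad A_2:=\sum_e\Var(h_e)\Tr(B_e\G B_e\G).
\]
If $\beta=1$, the matrices $K_u$ are symmetric, so $\G_{ba}=\G_{ab}^{\mathsf T}$. Summing over $e$, we find for both values of $\beta$ that
\begin{align*}
A_1&=\frac2{\beta n}\sum_{a,b}S_{[a][b]}\tr\G_{ab}\tr\G'_{ba}+\frac{m_2-2/\beta}n\sum_aS_{[a][a]}\tr\G_{aa}\tr\G'_{aa},\\
A_2&=n\sum_{x,y}S_{xy}\tr\big(\av\G_x\av\G_y\big)+\frac{2/\beta-1}n\sum_{a,b}S_{[a][b]}\tr(\G_{ab}\G_{ba}^{\mathsf T})+\frac{m_2-2/\beta}n\sum_aS_{[a][a]}\tr\G_{aa}^2 .
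\end{align*}

For $2\times2$ matrices $Z_1,Z_2$, the linear maps $X\mapsto Z_1XZ_2$ and $X\mapsto(Z_1XZ_2)^{\mathsf T}$ have traces $\tr Z_1\tr Z_2$ and $\tr(Z_1Z_2^{\mathsf T})$. Hence $n^{-1}$ times the double sum in $A_1$ is the trace of the operator $X\mapsto\av{\G(SX)\G'}$ on profiles. Likewise, $n^{-1}$ times the sum over $a,b$ in $A_2$ is the trace of $X\mapsto\tau\av{\G(SX)\G}$. The space of profiles has dimension $O_*(1)$, so Lemma \ref{lem:local} gives
\begin{align}
A_1&=\frac2\beta\Tr\frac{\cC S}{1-u\,\cC S}+\Big(m_2-\frac2\beta\Big)\sum_xS_{xx}\tr M_x\tr M'_x+O_*(n^{-1/2}),\label{A1}\\
A_2&=n\sum_{x,y}S_{xy}\tr\big(\av\G_x\av\G_y\big)+\Big(\frac2\beta-1\Big)\Tr\Big[\tau\frac{\cC S}{1-u^2\cC S}\Big]+\Big(m_2-\frac2\beta\Big)\sum_xS_{xx}\tr M_x^2+O_*(n^{-1/2}).\label{A2}
\end{align}
In \eqref{A2} the operator $\cC$ is taken at $\varphi'=\varphi$.

\subsection{Estimate on $I_2$}

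For an off-diagonal coordinate, $\varkappa_3(h_e)$ equals $(S_{[a][b]}/n)^{3/2}$ times a constant that depends only on whether $h_e$ is a real or an imaginary part. By \eqref{parity}, each term of $I_2$ has one or three off-diagonal blocks. By \eqref{hs}, the terms with three add up to $O_*(n^{-1/2})$ times derivatives of $f$.

For the other terms we fix the sites $[a]$ and $[b]$, the indices in $\C^2$ and the integration variables. What remains is a sum $n^{-3/2}\sum_{a<b}v_aZ_{ab}w_b$. Here $v_a,w_b=O_*(1)$ come from the diagonal blocks, and $Z$ is an $n\times n$ submatrix of a Green function or of its transpose.

By splitting the index set dyadically, the part $a<b$ of $Z$ can be written as a sum of $O(\log n)$ matrices, each of which is a direct sum of submatrices of $Z$. Its norm is therefore at most $C\|Z\|\log n$. The sum is thus $O_*(n^{-3/2}\cdot n)$, and
\begin{equation}\label{I2}
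I_2\approx0 .
\end{equation}

\subsection{Estimate on $I_3$}

The fourth cumulants of the coordinates belonging to a pair $a<b$ add up to $c_4S_{[a][b]}^2/n^2$. By \eqref{parity}, each term of $I_3$ has an even number of off-diagonal blocks. By \eqref{hs}, those with at least two contribute $\approx0$.

A term without off-diagonal blocks can only occur if every trace has an even number of factors $B_e$. The corresponding part of $\frac16\partial_e^3[f\Tr(B_e\G)]$ is
\[
-u^3f\,\Tr(B_e\G)^4+\frac u2f'\,\Tr(B_e\G)^2\int\Tr(B_e\G')^2\dd\nu(\varphi').
\]
Without off-diagonal blocks, $\Tr(B_e\G)^2$ reduces to $2\tr(\G_{aa}\G_{bb})$, and $\Tr(B_e\G)^4$ to $2\tr(\G_{aa}\G_{bb}\G_{aa}\G_{bb})$. Using \eqref{ll1} and summing over $a<b$, we get
\begin{equation}\label{I3}
I_3\approx-c_4u^3\,\E f\sum_{x,y}S_{xy}^2\tr(M_xM_yM_xM_y)+c_4u\,\E f'\int\sum_{x,y}S_{xy}^2\tr(M_xM_y)\tr(M'_xM'_y)\,\dd\nu(\varphi').
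\end{equation}

\subsection{Adding up the contributions}

The only random term left is the first term of \eqref{A2}. We combine it with the term $2u\Tr(\G SM)$ in \eqref{F}. By \eqref{ll1},
\begin{align*}
2\Tr(\G SM)-n\sum_{x,y}S_{xy}\tr\big(\av\G_x\av\G_y\big)&=n\sum_{x,y}S_{xy}\tr\Big(M_xM_y-(\av\G-M)_x(\av\G-M)_y\Big)\\
&=n\sum_{x,y}S_{xy}\tr(M_xM_y)+O_*(n^{-1}).
\end{align*}
We now insert \eqref{A1}--\eqref{I3} in \eqref{sum} and integrate over $u$. Since
\[
\int_0^1\frac{\cC S}{1-u\,\cC S}\dd u=-\log(1-\cC S),\qquad\int_0^1\frac{u\,\cC S}{1-u^2\cC S}\dd u=-\frac12\log(1-\cC S),
\]
the coefficient of $\E f'$ is $\int\mathcal K(\varphi,\varphi')\dd\nu(\varphi')$. The coefficient of $\E f$ is $\frac n2\sum_{x,y}S_{xy}\tr(M_xM_y)+b(\varphi)$. This proves Lemma \ref{lem:main}.

\section{Proof of Theorem \ref{thm:ucf}}\label{sec:variance}

In this section we compute the limit of $V_n$. Call a sequence of functions of $(\varphi,\varphi')$, analytic near the origin, \emph{negligible} if each of its Taylor coefficients of total degree at least four tends to zero. The measure $\nu\otimes\nu$ only sees finitely many coefficients, those of $\varphi^{2j}\varphi'^{2k}$ with $j,k\ge1$. So negligible functions do not affect $\lim V_n$. By Cauchy's estimates and $|\Lambda|=O(L^3)$, the following are negligible:
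\begin{itemize}
\item[(N1)] polynomials of degree at most two;
\item[(N2)] functions tending to zero uniformly on a fixed polydisc;
\item[(N3)] functions that are analytic and $O(|\Lambda|)$ on $\mathbb D:=\{|\eps\varphi|,|\eps\varphi'|\le c\}$.
\end{itemize}

\begin{lemma}\label{lem:limit}
Up to a negligible function,
\[
\mathcal K(\varphi,\varphi')=\frac2\beta\sum_{k\ge2}\frac{\zeta(k)}k\bigg[\Big(\frac{\varphi+\varphi'}2\Big)^{2k}+\Big(\frac{\varphi-\varphi'}2\Big)^{2k}\bigg].
\]
\end{lemma}

Let us first deduce the theorem. For $j,k\ge1$, the coefficient of $(\varphi/2)^{2j}(\varphi'/2)^{2k}$ in this series is $V_{jk}$. Hence $V_n\to V:=\sum_{j,k}y_jy_kV_{jk}$. Integrating \eqref{ode} gives $\psi(\lambda)\to e^{-V\lambda^2/2}$, and the joint convergence in distribution follows from the Cram\'er--Wold device.

For the moments we use \eqref{stein} with a multiple of $y^q$:
\[
\E(Y^\circ)^{q+1}=qV_n\E(Y^\circ)^{q-1}+O\big(n^{-1/4}\E(1+|Y^\circ|)^q\big).
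\]
For odd $q$, H\"older's inequality and induction show that all even moments are bounded. The error terms therefore tend to zero, and the moments converge to the Gaussian ones. Mixed moments follow by polarization. It remains to prove Lemma \ref{lem:limit}.

\subsection{The rotating frame}

If $S_{xy}\ne0$, the trace of a product of the matrices $M_x$ and $M_y$ depends only on $D_x$, $D_y$ and $\theta_y-\theta_x$. By Lemma \ref{lem:profile} it is analytic and bounded for $|\eps\varphi|\le c_0$. Thus the last two terms of \eqref{kernel} are of type (N3), and we only need to study $\det(1-\cC S)$.

In the rest of the paper, profiles carry the inner product $\sum_x\tr X_x^*X_x$, and norms of operators on profiles refer to it. Substitute $X_x=U_xZ_xU_x'^{-1}$, and define $\mathbf JZ:=JZ$ and $\mathbf J'Z:=-ZJ$. Then $1-\cC S$ is similar to $\mathbf D\mathbf N$, where $\mathbf N:=\mathbf D^{-1}-\mathbf S$ and
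\[
(\mathbf DZ)_x:=D_xZ_xD_x',\qquad(\mathbf SZ)_x:=\sum_yS_{xy}\exp\Big(\frac{\theta_y-\theta_x}2\mathbf J+\frac{\theta'_y-\theta'_x}2\mathbf J'\Big)Z_y .
\]
These operators are analytic and bounded on $\mathbb D$.

We split $2\times2$ matrices into their diagonal part (d) and off-diagonal part (o). The operator $\mathbf D$ preserves the two parts. The operators $\mathbf J$ and $\mathbf J'$ commute, have square $-1$ and exchange the two parts. Hence, under $(\varphi,\varphi')\mapsto(-\varphi,-\varphi')$, the blocks $\mathbf N_{\rm dd}$, $\mathbf N_{\rm oo}$ are even and the blocks $\mathbf N_{\rm do}$, $\mathbf N_{\rm od}$ are odd.

Let $\Delta_1$ be the Dirichlet Laplacian in the first direction. Let $(\nabla f)(x):=f(x+e_1)-f(x-e_1)$, with $f=0$ outside $\Lambda$. By \eqref{expansion}, for bounded $\varphi,\varphi'$,
\begin{equation}\label{Sexp}
\mathbf S=S+\alpha\nabla\mathbf A+\alpha\Big(1+\frac{\Delta_1}2\Big)\mathbf A^2+O(\eps^3),\qquad\mathbf A:=\frac\eps2(\varphi\mathbf J+\varphi'\mathbf J').
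\end{equation}

\subsection{The diagonal modes}

At the origin, $\mathbf N_{\rm dd}$ equals $\mathbf N_0:=(m^{-2}-S)\oplus(m^2-S)$. The spectrum of $S$ lies in $[1-4d\alpha,1]\subset(-1,1]$, while $|m^2|=1$ and $m^2\ne1$. So $\|\mathbf N_0^{-1}\|\le C$. After decreasing the constant in the definition of $\mathbb D$, we have $\|\mathbf N_0^{-1}\mathbf N_{\rm dd}-1\|\le\frac12$ on $\mathbb D$. By Schur's formula,
\begin{equation}\label{schur}
\det(1-\cC S)=\det\mathbf D\cdot\det\mathbf N_{\rm dd}\cdot\det\widehat{\mathbf N},\qquad\widehat{\mathbf N}:=\mathbf N_{\rm oo}-\mathbf N_{\rm od}\mathbf N_{\rm dd}^{-1}\mathbf N_{\rm do}.
\end{equation}
The logarithms of the first two factors are of type (N3).

\subsection{The diffusive modes}

The operator $\widehat{\mathbf N}$ is even, analytic and bounded on $\mathbb D$. On off-diagonal matrices, $\mathbf D$ multiplies the two entries by $m_x^+m_x'^-$ and $m_x^-m_x'^+$. From \eqref{expansion} and \eqref{Sexp} we obtain, for $|\varphi|,|\varphi'|\le\varphi_0$,
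\begin{equation}\label{Nhat}
\alpha^{-1}\widehat{\mathbf N}=-\Delta-\eps^2\mathbf W+\mathbf E_1+\mathbf E_2+\mathbf E_3,\qquad\mathbf W:=\frac{\varphi^2+\varphi'^2}2+\eps^{-2}\mathbf A^2=\frac{\varphi^2+\varphi'^2}4+\frac{\varphi\varphi'}2\mathbf J\mathbf J'.
\end{equation}
The terms $\mathbf E_1$ and $\mathbf E_2$ are homogeneous quadratic in $(\varphi,\varphi')$. The first is the multiplication operator coming from the $r_x^\pm$, so
\[
\|\mathbf E_1(x)\|\le C\eps^2e^{-c\min(x_1,L+1-x_1)}.
\]
The other two terms satisfy
\[
\mathbf E_2=-\tfrac12\Delta_1\mathbf A^2-\alpha\nabla\mathbf A\,\mathbf N_0^{-1}\,\mathbf A\nabla,\qquad\|\mathbf E_3\|\le C\eps^4 .
\]
Since $\mathbf J\mathbf J'\sigma_1=-\sigma_1$ and $\mathbf J\mathbf J'\sigma_2=\sigma_2$, we have
\begin{equation}\label{W}
\mathbf W\sigma_1=\Big(\frac{\varphi-\varphi'}2\Big)^2\sigma_1,\qquad\mathbf W\sigma_2=\Big(\frac{\varphi+\varphi'}2\Big)^2\sigma_2 .
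\end{equation}

Let $\Gamma:=(-\Delta)^{-1/2}$. The eigenvalues of $-\eps^{-2}\Delta$ are
\begin{equation}\label{eig}
4\eps^{-2}\Big(\sin^2\frac{\pi\eps s_1}2+\sum_{i=2}^d\sin^2\frac{\pi s_i}{2L_i}\Big)\ge c|s|^2,\qquad1\le s_1\le L,\quad0\le s_i<L_i .
\end{equation}
Thus $\|\eps\Gamma\|\le C$. Since $d\le3$, dominated convergence gives
\begin{equation}\label{zeta}
\Tr(\eps\Gamma)^{2k}\to\zeta(k)<\infty,\qquad k\ge2 .
\end{equation}

We claim that
\begin{equation}\label{small}
\|\Gamma\mathbf E_i\Gamma\|_{\HS}\to0\quad(i=1,2,3),\qquad\Tr(\Gamma\mathbf E_3\Gamma)\to0 .
\end{equation}
The normalized eigenfunctions of $\Delta_1$ are bounded by $\sqrt{2\eps}$. So the sum of $(\Gamma^4)_{xx}$ over a slice $\{x_1=\text{const}\}$ is at most $2\eps\Tr\Gamma^4$. Hence
\[
\|\Gamma\mathbf E_1\Gamma\|_{\HS}^2=\Tr(\mathbf E_1^*\Gamma^2\mathbf E_1\Gamma^2)\le C\sum_x\|\mathbf E_1(x)\|^2(\Gamma^4)_{xx}\le C\eps\Tr(\eps\Gamma)^4\to0 .
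\]
Next, $\|\Gamma\Delta_1\Gamma\|\le1$ and $\|\Gamma\nabla\|=\|\nabla\Gamma\|\le2$. Therefore
\begin{equation}\label{E2}
\|\Gamma\mathbf E_2\Gamma\|+\|\Gamma\mathbf E_3\Gamma\|\le C\eps^2,
\end{equation}
and the corresponding Hilbert--Schmidt norms are at most $C\eps^2|\Lambda|^{1/2}\to0$. Finally,
\[
|\Tr(\Gamma\mathbf E_3\Gamma)|\le C\eps^4\Tr\Gamma^2\le C\eps^4(|\Lambda|\Tr\Gamma^4)^{1/2}\le C\eps^2|\Lambda|^{1/2}.
\]
This proves \eqref{small}.

Set $\mathbf Z_0:=-\eps^2\Gamma^2\mathbf W$ and $\mathbf Z:=\mathbf Z_0+\Gamma(\mathbf E_1+\mathbf E_2+\mathbf E_3)\Gamma$. On a sufficiently small fixed polydisc, both have norm at most $\frac12$ and bounded Hilbert--Schmidt norm. By \eqref{Nhat}, up to an additive constant,
\begin{equation}\label{logdet}
\log\det\widehat{\mathbf N}=\Tr\mathbf Z-\sum_{k\ge2}\frac1k\Tr(-\mathbf Z)^k .
\end{equation}
The term $\Tr\mathbf Z$ is in general unbounded for $d\ge2$. However, it is the sum of a quadratic polynomial and $\Tr(\Gamma\mathbf E_3\Gamma)$, so it is negligible by (N1) and (N2). For $k\ge2$,
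\[
|\Tr\mathbf Z^k-\Tr\mathbf Z_0^k|\le k2^{2-k}\|\mathbf Z-\mathbf Z_0\|_{\HS}\big(\|\mathbf Z\|_{\HS}+\|\mathbf Z_0\|_{\HS}\big).
\]
By \eqref{small} and (N2) we may therefore replace $\mathbf Z$ by $\mathbf Z_0$ in the series. By \eqref{W},
\[
\Tr(-\mathbf Z_0)^k=\Tr(\eps\Gamma)^{2k}\cdot\bigg[\Big(\frac{\varphi+\varphi'}2\Big)^{2k}+\Big(\frac{\varphi-\varphi'}2\Big)^{2k}\bigg].
\]
Together with \eqref{zeta}, \eqref{schur} and \eqref{kernel}, this proves Lemma \ref{lem:limit}, and hence Theorem \ref{thm:ucf}.

\section{Proof of Theorem \ref{thm:mean} and computation of the bias}\label{sec:mean}

By \eqref{mean}, $\E\Tr p_k(t^*t)$ equals $-4^k$ times the coefficient of $\varphi^{2k}$ in $n\,\Xi+b$, up to an error $O(n^{-1/4})$.

\subsection{Ohm's law and the bimodal law}

Let a dot denote the derivative in $\varphi$. By \eqref{dyson}, the derivative of the profile $M^{-1}+SM$ equals $-\alpha\dot\Sigma(\varphi)$ on the face $x_1=L$ and vanishes elsewhere. Using this in \eqref{Xi}, and then \eqref{current} at $x=L$, we get
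\[
\dot\Xi=\sum_x\tr\big[(SM-M^{-1})_x\dot M_x\big]=\sum_x\tr\Big[M_x\frac{\dd}{\dd\varphi}(M^{-1}+SM)_x\Big]=-\alpha A\tr\big(M_L\dot\Sigma(\varphi)\big)=-2\alpha\rho^2A\,j(\varphi).
\]
By \eqref{j} and $4\rho^2=4-E^2$,
\begin{equation}\label{ohm}
n\,\Xi(\varphi)=n\,\Xi(0)-g_0\big((\varphi/2)^2+O(\eps^2|\varphi|^4)\big).
\end{equation}
Lemma \ref{lem:stab} gives $b=O_*(1)$, whereas $g_0\ge cn/R$. Thus $g_0^{-1}\E\Tr p_k(t^*t)\to\delta_{k1}$. By Theorem \ref{thm:ucf}, $g_0^{-1}\Tr p_k(t^*t)$ converges in probability to the same limit.

On the other hand, expanding the logarithm and evaluating the Beta integrals gives
\[
-\int_0^1\log(1-Ts^2)\frac{\dd T}{2T\sqrt{1-T}}=\sum_{k\ge1}\frac{2^{2k-1}s^{2k}}{k^2\binom{2k}k}=\arcsin^2s .
\]
With $s=\sin(\varphi/2)$, this says that $\int_0^1\frac{p_k(T)}T\frac{\dd T}{2\sqrt{1-T}}=\delta_{k1}$. The functions $p_k(T)/T$ span all polynomials, so the last claim of Theorem \ref{thm:mean} follows.

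\subsection{Weak localization}

It remains to find the coefficient of $\varphi^2$ in $b$. By Cauchy's estimate, a function of type (N3) contributes $O(\eps^2|\Lambda|)=O(A/L)$ to this coefficient. This applies to the last two terms of \eqref{bias}.

Let $\varphi'=\varphi$. Since $U_x^{-1}=U_x^{\mathsf T}$, the transposition $\tau$ commutes with the change of frame and with $\mathbf D$ and $\mathbf S$. Thus $\Tr[\tau\log(1-\cC S)]$ is the log-determinant of $\mathbf D\mathbf N$ on symmetric profiles minus the one on antisymmetric profiles. We apply \eqref{schur} and \eqref{logdet} on each of these two subspaces. Up to $O(A/L)\varphi^2$, the quadratic term of $\Tr[\tau\log(1-\cC S)]$ is then
\[
\Tr(\tau\mathbf Z_0)+\Tr(\tau\Gamma\mathbf E_1\Gamma)+\Tr(\tau\Gamma\mathbf E_2\Gamma).
\]
The third term is $O(\eps^2|\Lambda|)$ by \eqref{E2}. The second is $O(\eps^2A)$, because
\[
(\Gamma^2)_{xx}\le((-\Delta_1)^{-1})_{xx}\le\min(x_1,L+1-x_1).
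\]
By \eqref{W} and $\tau\sigma_2=-\sigma_2$, the first term equals $\varphi^2\eps^2\Tr\Gamma^2$.

The coefficient of $\varphi^2$ in $b$ is therefore $(\frac1\beta-\frac12)\eps^2\Tr(-\Delta)^{-1}+O(A/L)$. Together with \eqref{ohm} and $n^{-1/4}\le A/L$, this proves \eqref{wl}.

For $d=1$ we have $\Tr(-\Delta)^{-1}=L(L+2)/6$. For $d=2$ and $\ell_2>0$, comparing the sum of the reciprocals of \eqref{eig} with an integral gives $\eps^2\Tr(-\Delta)^{-1}=\frac{L_2}{2\pi L}\log L+O(1)$. This completes the proof of Theorem \ref{thm:mean}.

\appendix

\section{Proofs of auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:det}]
We have $K(0)^{-1}=\diag(G,G^*)$ and $K(\varphi)-K(0)=-\ii\alpha\rho\,P_{\mathrm r}\otimes(Q(\varphi)-\sigma_3)$. Let $r:=P_{\mathrm r}\mathsf SP_{\mathrm r}$, $\mathsf s:=\sin(\varphi/2)$ and $\mathsf c:=\cos(\varphi/2)$. By \eqref{scatt}, on the range of $P_{\mathrm r}$,
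\[
\ii\alpha\rho\,P_{\mathrm r}GP_{\mathrm r}=\tfrac12(r-1),\qquad\ii\alpha\rho\,P_{\mathrm r}G^*P_{\mathrm r}=\tfrac12(1-r^*).
\]
Hence $\det K(\varphi)/\det K(0)$ is the determinant of
\[
1-\begin{pmatrix}-\mathsf s^2&\mathsf{sc}\\\mathsf{sc}&\mathsf s^2\end{pmatrix}\begin{pmatrix}r-1&0\\0&1-r^*\end{pmatrix}=\begin{pmatrix}\mathsf c&-\mathsf s\\\mathsf s&\mathsf c\end{pmatrix}\begin{pmatrix}\mathsf c&\mathsf sr^*\\-\mathsf sr&\mathsf c\end{pmatrix},
\]
which equals $\det(\mathsf c^2+\mathsf s^2rr^*)$. The unitarity of $\mathsf S$ gives $rr^*=1-tt^*$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cumulant}]
Condition on the coordinates other than $h:=h_e$, and assume that $\Omega_e$ holds. Let $\Pi$ be the Taylor polynomial of degree $l$ of $\Phi$ at $h=0$. By the relation between moments and cumulants,
\[
\E[h\Pi(h)]=\sum_{k=1}^l\frac{\varkappa_{k+1}(h)}{k!}\E\,\Pi^{(k)}(h).
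\]
For $h\in I_n$ and $0\le k\le l$ we have $|\partial_e^k\Phi-\Pi^{(k)}|\le|h|^{l+1-k}\sup_{I_n}|\partial_e^{l+1}\Phi|$. Since $\E|h|^p$ and $\varkappa_p(h)$ are $O(n^{-p/2})$, replacing $\Pi$ by $\Phi$ produces the stated error. The event $\{h\notin I_n\}$ and the complement of $\Omega_e$ contribute $O(n^{-D})$, by the polynomial bounds and the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
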